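\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\E{{\mathbb E}}
\newcommand\Var{{\mathrm{Var}}}
\newcommand\Pf{{\mathrm{Pf}}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\sd{\mathbin{\triangle}}
\newcommand\eps{\varepsilon}
\newcommand\sg{\operatorname{sg}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{Counting minimally connected hypergraphs\\ in a given host}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1989 Jerrum and Sinclair showed how to approximate the number of matchings of any graph in polynomial time, and the number of perfect matchings in time polynomial in the ratio of near-perfect to perfect matchings. We extend both results to spanning forests and trees of $3$-uniform hypergraphs, and the second to the matroid parity problem with determinantal or Pfaffian weights. In particular, there is a fully polynomial randomized approximation scheme for the number of rooted spanning forests of every $3$-uniform hypergraph, and for the number of spanning trees of every Steiner triple system. The main step is a polynomial spectral gap for any determinantal or Pfaffian measure with bounded interactions on disjoint pairs of elements, uniformly in the external field. The proof uses neither canonical paths nor log-concavity. It rests on a triangle inequality for products of multilinear forms, obtained with the adaptive bases used in quantum state certification.
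\end{abstract}

\section{Introduction and results}

The main result of this paper has a combinatorial form and a probabilistic one. The first is an approximate count of the sparsest connected spanning subhypergraphs of a given hypergraph. The second is a bound on the mixing time of a random walk on the bases of a matrix whose columns interact in pairs.

Our hypergraphs may have repeated edges. A hypergraph is a \emph{forest} if its vertex--edge incidence graph has no cycle, and a \emph{tree} if it is also connected. A connected $r$-uniform hypergraph on $s$ vertices has at least $(s-1)/(r-1)$ edges, with equality exactly for trees. We write $t(H)$ for the number of spanning trees of $H$, and $t_3(H)$ for the number of spanning forests with three components.

Counting the connected $m$-edge spanning subhypergraphs of a `host' $H$ is a well understood problem when $H$ is complete. Bender, Canfield and McKay~\cite{BCM} found the asymptotics for graphs. For $r\ge3$ the ranges of $m$ were treated by Behrisch, Coja-Oghlan and Kang~\cite{BCK} and by Bollob\'as and Riordan~\cite{BRsparse}, with the dense range settled in~\cite{BRdense}. For a general host one looks for an algorithm in place of a formula, and the least value of $m$ already separates the uniformities. When $r=2$, Kirchhoff's determinant gives $t(H)$. When $r\ge4$, it is NP-hard to decide whether $t(H)>0$. In the remaining case $r=3$, Lov\'asz's matroid parity algorithm~\cite{Lov} finds a spanning tree in polynomial time, while computing $t(H)$ is \#P-complete; see~\cite{CMSS,GdM}. It is this case that we study.

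To \emph{$\eps$-approximate} a number $Z$ is to output, with probability at least $3/4$, a number between $(1-\eps)Z$ and $(1+\eps)Z$. An algorithm doing so in time polynomial in the input size and $1/\eps$ is a \emph{fully polynomial randomized approximation scheme}, or FPRAS. A \emph{rooted} forest is a forest with one marked vertex in each component.

\begin{theorem}\label{thforest}
There is an FPRAS for $t(H)$ on the class of hypergraphs $H$ in which every edge has size $2$ or $3$, and the edges of size $2$ form a connected spanning graph. In particular, there is an FPRAS for the number of rooted spanning forests of an arbitrary $3$-uniform hypergraph.
\end{theorem}

The second statement follows from the first by adding a new vertex and joining it to every old vertex by an edge of size $2$. Unless $\mathrm{NP}=\mathrm{RP}$, the first statement becomes false if edges of size $4$ are allowed; see the Appendix.

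\begin{theorem}\label{thtree}
Given a $3$-uniform hypergraph $H$ with $t(H)>0$, and a number $R\ge t_3(H)/t(H)$, one can $\eps$-approximate $t(H)$ in time polynomial in the size of $H$, $R$ and $1/\eps$.
\end{theorem}

The \emph{link} of a vertex $v$ is the graph on $V(H)\setminus\{v\}$ whose edges are the pairs that form an edge of $H$ with $v$.

\begin{corollary}\label{clink}
There is an FPRAS for $t(H)$ on the class of $3$-uniform hypergraphs in which every link has a perfect matching.
\end{corollary}

This class contains all Steiner triple systems. By Dirac's theorem it also contains all simple $3$-uniform hypergraphs of odd order $s$ in which each pair of vertices lies in at least $(s-1)/2$ edges.

\begin{remark}
We do not obtain an FPRAS for $t(H)$ for \emph{all} $3$-uniform $H$: the ratio in Theorem~\ref{thtree} can be exponentially large. Nor do we count connected subhypergraphs with more than the minimum number of edges.
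\end{remark}

\subsection{Comparison to related results}

If all edges of $H$ pass through one vertex, then the spanning trees of $H$ are the perfect matchings of a graph. For such hosts Theorems~\ref{thforest} and~\ref{thtree} are the two theorems of Jerrum and Sinclair~\cite{JS} mentioned in the abstract; the Appendix gives the translation. For perfect matchings the dependence on $R$ was removed by Jerrum, Sinclair and Vigoda~\cite{JSV} in the bipartite case, and very recently by OpenAI~\cite{OAmatch} in general; see also Liu and Meng~\cite{LM}. All these proofs use the fact that two perfect matchings differ in disjoint alternating cycles, each of which can be switched separately. For spanning trees of a hypergraph this fails, because acyclicity is a global constraint.

Global constraints of this type can be handled by negative correlation~\cite{FM} or by log-concave polynomials~\cite{ALOV}. Using log-concavity, OpenAI~\cite{OAbases} and Chen and Liu~\cite{CL} gave an FPRAS for the common bases of \emph{two} matroids. This is the bipartite case of the matroid parity problem: each pair has one element in each of two separate matroids. In our problem the pairs lie inside a single matroid, so the difficulties of non-bipartite matching and of matroid intersection occur together. Our plan of first making the pair constraints soft, and proving a Poincar\'e inequality that is uniform in the external field, is also that of~\cite{CL}, but the proof of the inequality is different. The results of~\cite{OAbases,CL} apply to arbitrary matroids, while ours need a determinant or a Pfaffian.

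Masbaum and Vaintrob~\cite{MV} expressed a \emph{signed} count of the spanning trees of a $3$-uniform hypergraph as a Pfaffian. This gives $t(H)$ exactly for the special hosts in which the signs can be made to agree~\cite{GdM,MO}. We know of no earlier published approximation scheme for the classes in Theorem~\ref{thforest} or Corollary~\ref{clink}.

One ingredient comes from quantum information theory. Gupta, He and O'Donnell~\cite{GHO} certify an arbitrary quantum state using `decision tree bases' in which two given vectors have entries of equal modulus; a related device appears in~\cite{WSHV}. Lemma~\ref{lbal} below is a version of their construction, and the proof of Lemma~\ref{lwron} adapts their analysis. Here these bases appear only in the proof, and are never computed. What we add is the product inequality~\eqref{triangle}, and an identity showing that a single random walk controls all such bases at once.

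\subsection{Probabilistic reformulation}

Let $E=[N]$. For $X\subseteq E$ and $a\in E$ write $X\sd a$ for $X\sd\{a\}$, and set
\[
 \sg_a(X)=(-1)^{|\{b\in X\,:\,b<a\}|}.
\]
Call a non-zero function $\psi\colon 2^E\to\CC$ a \emph{Wick function} if all sets in its support have sizes of the same parity and, for all $X,Y\subseteq E$,
\begin{equation}\label{wick}
 \sum_{a\in X\sd Y}\sg_a(X\sd Y)\,\psi(X\sd a)\,\psi(Y\sd a)=0.
\end{equation}
There are two standard examples, discussed in Section~\ref{sec_wick}.
\begin{itemize}
\item[(a)] $A$ is a matrix with $N$ columns and linearly independent rows, and $\psi(X)=\det A_X$, where $A_X$ consists of the columns in $X$. We set $\psi(X)=0$ if $A_X$ is not square.
\item[(b)] $C$ is a skew-symmetric $N$-by-$N$ matrix, and $\psi(X)=\Pf\,C_X$, where $C_X$ is the principal submatrix on $X$. Here $\psi(\emptyset)=1$, and $\psi(X)=0$ if $|X|$ is odd.
\end{itemize}
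Multiplying $\psi(X)$ by $\prod_{a\in X}\lambda_a$, for any non-zero $\lambda_a$, preserves~\eqref{wick}. So arbitrary external fields are included.

Partition $E$ into consecutive intervals $B_1,\ldots,B_n$, called \emph{blocks}, each of size $1$ or $2$, and write $X_j=X\cap B_j$. (In the examples, reordering $E$ changes only signs, so any partition into singletons and pairs may be used.) An \emph{interaction} is a function $\kappa(X)=\prod_j\kappa_j(X_j)$ with each $\kappa_j$ positive. For $0<\delta\le1$ we call it \emph{$\delta$-bounded} if $\kappa(X\sd a)\ge\delta\kappa(X)$ for all $X$ and $a$. Put
\[
 w(X)=|\psi(X)|^2\kappa(X),\qquad Z=\sum_Xw(X),\qquad \pi(X)=w(X)/Z.
\]

The \emph{exchange walk} on the support of $\pi$ moves as follows. From $X$, choose $a\in E$ uniformly and let $X'=X\sd a$. Then go to $X'\sd b$, where $b\in E$ is chosen with probability proportional to $w(X'\sd b)$. In example (a) this exchanges at most one element of a basis. The walk is reversible with respect to $\pi$.

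\begin{theorem}\label{thgap}
For every Wick function $\psi$ and every $\delta$-bounded interaction $\kappa$, the exchange walk has non-negative eigenvalues and spectral gap at least
\[
 \frac{\delta^4}{324N^4}.
\]
\end{theorem}

The interaction in a block may be attractive or repulsive, and the bound does not depend on $\psi$. What matters most is that it is polynomial in $\delta$, since we shall take $\delta$ to be an inverse power of $N$.

Say that $X$ \emph{splits} $B_j$ if $|B_j|=2$ and $|X_j|=1$. Let $d(X)$ be the number of blocks split by $X$, and let
\[
 Z_d=\sum_{X\,:\,d(X)=d}|\psi(X)|^2.
\]

\begin{theorem}\label{thparity}
Let $\psi$ be given by a matrix over $\QQ(\sqrt{-1})$ as in (a) or (b), and let all blocks have size $2$. Suppose that $Z_0>0$, and that we are given $R\ge Z_2/Z_0$. Then one can $\eps$-approximate $Z_0$ in time polynomial in the input size, $R$ and $1/\eps$.
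\end{theorem}

When $A$ is totally unimodular, $Z_0$ is the number of bases that are unions of blocks. Thus Theorem~\ref{thparity} counts the solutions of the parity problem in a regular matroid.

Sections~\ref{sec_forms} and~\ref{sec_wick} contain lemmas on multilinear forms and on Wick functions, respectively. They are combined in Section~\ref{sec_gap} to prove Theorem~\ref{thgap}. The counting results are deduced in Section~\ref{sec_count}. The Appendix treats hosts whose edges all share a vertex.

\section{Multilinear preliminaries}\label{sec_forms}

Let $\Lambda_1,\ldots,\Lambda_n$ be non-empty sets, each with at most four elements. A \emph{form} is a multilinear function
\[
 f(u)=\sum_{\alpha\in\Lambda_1\times\cdots\times\Lambda_n}c_\alpha\prod_{j=1}^nu_j(\alpha_j)
\]
of $u=(u_1,\ldots,u_n)$, where $u_j\in\CC^{\Lambda_j}$. We write $\ip{f}{g}$ and $\|f\|$ for the usual Hermitian inner product (linear in $f$) and norm of the coefficient vectors. If $\sigma=(u_1,\ldots,u_k)$, then $f_\sigma$ is the form in $u_{k+1},\ldots,u_n$ obtained by fixing the first $k$ arguments. A form in no variables is a number.

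An \emph{adaptive basis} is a set $\cB$ of sequences $u$ built as follows. Choose an orthonormal basis of $\CC^{\Lambda_1}$, and let $u_1$ range over it. For each $u_1$ choose an orthonormal basis of $\CC^{\Lambda_2}$, which may depend on $u_1$, and let $u_2$ range over it. Continue in this way up to $u_n$. The initial segments of the sequences in $\cB$ are its \emph{nodes}. For a node $\sigma$ of length less than $n$, Parseval's identity gives
\begin{equation}\label{parseval}
 \ip{f_\sigma}{g_\sigma}=\sum_v\ip{f_{\sigma v}}{g_{\sigma v}},
\end{equation}
where $v$ runs over the basis chosen at $\sigma$. Iterating, $\ip fg=\sum_{u\in\cB}f(u)\overline{g(u)}$.

\begin{lemma}\label{lbal}
If $\|f\|=\|g\|$, then there is an adaptive basis $\cB$ with $|f(u)|=|g(u)|$ for all $u\in\cB$.
\end{lemma}
\begin{proof}
The case $n=0$ is trivial. For $n\ge1$, the function $q(v)=\|f_v\|^2-\|g_v\|^2$ is a Hermitian quadratic form on $\CC^{\Lambda_1}$, with trace $\|f\|^2-\|g\|^2=0$. Take an orthonormal eigenbasis for $q$ and apply the discrete Fourier transform to it. Each vector $v$ of the resulting orthonormal basis has coordinates of equal modulus in the eigenbasis, so $q(v)=0$. Now apply induction to each pair $f_v,g_v$.
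\end{proof}

For a polynomial function $Q$ of $u$, define the seminorm
\[
 \|Q\|_*=\sup_{\cB}\sum_{u\in\cB}|Q(u)|,
\]
the supremum being over all adaptive bases.

\begin{lemma}\label{lprod}
For any forms $f$ and $g$ we have $\|fg\|_*=\|f\|\,\|g\|$, and the supremum is attained. Consequently, if $f$, $g$, $f_i$ and $g_i$ are forms, then
\begin{equation}\label{triangle}
 fg=\sum_if_ig_i\quad\hbox{implies}\quad\|f\|\,\|g\|\le\sum_i\|f_i\|\,\|g_i\|.
\end{equation}
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality gives $\sum_{u\in\cB}|f(u)g(u)|\le\|f\|\,\|g\|$ for every $\cB$. If $f$ and $g$ are non-zero, equality holds for the basis obtained by applying Lemma~\ref{lbal} to $f/\|f\|$ and $g/\|g\|$. Then \eqref{triangle} is the triangle inequality for $\|\cdot\|_*$.
\end{proof}

Our next lemma says that two forms are nearly proportional if their Wronskians are small. For $k\in[n]$ and $\alpha\in\Lambda_k$, let $f^\alpha$ be the coefficient of $u_k(\alpha)$ in $f$. This is a form in the variables $u_j$, $j\ne k$. Given $f$, $g$ and distinct $\alpha,\beta\in\Lambda_k$, set
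\[
 W_{k,\alpha,\beta}=g^\alpha f^\beta-g^\beta f^\alpha.
\]
We take $\|W_{k,\alpha,\beta}\|_*$ with respect to these $n-1$ variables.

\begin{lemma}\label{lwron}
Let $f$ and $g$ be forms with $f\ne0$, and let $m=\ip gf/\|f\|^2$. Then
\[
 \|f\|\,\|g-mf\|\le3\sum_{k=1}^n\ \sum_{\{\alpha,\beta\}\subseteq\Lambda_k}\|W_{k,\alpha,\beta}\|_*.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lprod} there is an adaptive basis $\cB$ with
\[
 \|f\|\,\|g-mf\|=\sum_{u\in\cB}|f(u)|\,|g(u)-mf(u)|.
\]
For each node $\sigma$ with $f_\sigma\ne0$, put $m_\sigma=\ip{g_\sigma}{f_\sigma}/\|f_\sigma\|^2$. Choose $u\in\cB$ with probability $|f(u)|^2/\|f\|^2$, and let $M_k=m_{(u_1,\ldots,u_k)}$. By \eqref{parseval} this is a martingale, with $M_0=m$ and $M_n=g(u)/f(u)$. Hence
\begin{equation}\label{mart}
 \|f\|\,\|g-mf\|=\|f\|^2\,\E|M_n-M_0|\le\sum_{k=1}^n\|f\|^2\,\E|M_k-M_{k-1}|.
\end{equation}

Fix $k$, and a node $\sigma$ of length $k-1$ with $f_\sigma\ne0$. Let $v$ and $v'$ range over those vectors of the basis at $\sigma$ for which $p_v=\|f_{\sigma v}\|^2/\|f_\sigma\|^2$ is positive. Since $m_\sigma=\sum_vp_vm_{\sigma v}$, the contribution of $\sigma$ to the $k$th term of \eqref{mart} is
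\[
 \|f_\sigma\|^2\sum_vp_v|m_{\sigma v}-m_\sigma|
 \le\sum_{v\ne v'}\sqrt{p_vp_{v'}}\,\Delta_{v,v'},
\]
where
\[
 \Delta_{v,v'}=\|f_{\sigma v}\|\,\|f_{\sigma v'}\|\,|m_{\sigma v}-m_{\sigma v'}|.
\]
There are at most four vectors, so $\sum_{v\ne v'}\sqrt{p_vp_{v'}}=(\sum_v\sqrt{p_v})^2-1\le3$. The contribution is therefore either zero, or at most $3\Delta_{v,v'}$ for some pair $v\ne v'$. In the latter case fix such a pair.

Let $F=f_{\sigma v}/\|f_{\sigma v}\|$ and $F'=f_{\sigma v'}/\|f_{\sigma v'}\|$. By Lemma~\ref{lbal} there is an adaptive basis $\cB_\sigma$ for the variables $z=(u_{k+1},\ldots,u_n)$ on which $|F|=|F'|$. For each $z\in\cB_\sigma$ choose $\theta_z$ of modulus $1$ with $\theta_zF'(z)=\overline{F(z)}$. Then also $\theta_zF(z)=\overline{F'(z)}$, so
\begin{multline*}
 \sum_{z\in\cB_\sigma}\theta_z\bigl(g_{\sigma v}f_{\sigma v'}-g_{\sigma v'}f_{\sigma v}\bigr)(z)
 =\|f_{\sigma v'}\|\ip{g_{\sigma v}}{F}-\|f_{\sigma v}\|\ip{g_{\sigma v'}}{F'}\\
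 =\|f_{\sigma v}\|\,\|f_{\sigma v'}\|\,(m_{\sigma v}-m_{\sigma v'}).
\end{multline*}
On the other hand,
\[
 \bigl(g_{\sigma v}f_{\sigma v'}-g_{\sigma v'}f_{\sigma v}\bigr)(z)
 =\sum_{\{\alpha,\beta\}}\bigl(v(\alpha)v'(\beta)-v(\beta)v'(\alpha)\bigr)W_{k,\alpha,\beta}(\sigma,z).
\]
Each coefficient on the right has modulus at most $1$, as $v$ and $v'$ are unit vectors. Thus
\[
 \Delta_{v,v'}\le\sum_{\{\alpha,\beta\}}\ \sum_{z\in\cB_\sigma}|W_{k,\alpha,\beta}(\sigma,z)|.
\]

For the nodes $\sigma$ of length $k-1$ that contribute zero, choose $\cB_\sigma$ arbitrarily. The sequences $(\sigma,z)$ with $z\in\cB_\sigma$ then form an adaptive basis for the variables $u_j$, $j\ne k$. Summing over $\sigma$, the $k$th term of \eqref{mart} is at most $3\sum_{\{\alpha,\beta\}}\|W_{k,\alpha,\beta}\|_*$.
\end{proof}

\section{Wick function preliminaries}\label{sec_wick}

We first check the two examples. Note that $\sg_a(X\sd Y)=\sg_a(X)\sg_a(Y)$. In (a), let $A$ have $\ell$ rows and columns $A_1,\ldots,A_N$. Every term in \eqref{wick} vanishes unless, possibly after interchanging $X$ and $Y$, we have $|X|=\ell-1$ and $|Y|=\ell+1$. In that case Cramer's rule gives
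\[
 \sum_{a\in Y}\sg_a(Y)\det(A_{Y\setminus\{a\}})\,A_a=0.
\]
Applying the linear functional $x\mapsto\det(x,A_X)$ yields \eqref{wick}. In (b), equation \eqref{wick} is a classical identity for Pfaffians; see Dress and Wenzel~\cite{DW}.

The relations \eqref{wick} are preserved by a cyclic shift of the order on $E$. Indeed, if $|X\sd Y|$ is odd, then all terms vanish. If it is even, then moving the first element of $E$ to the end changes either all the signs or none.

From now on $\Lambda_j$ is the set of subsets of $B_j$. The coefficients of a form are thus indexed by the sets $X\subseteq E$. The next lemma is the only place where we use that blocks have at most two elements, apart from the value of the constant in Lemma~\ref{lwron}.

\begin{lemma}\label{lblock}
Let $\chi(X)=\prod_i\chi_i(X_i)$, where the $\chi_i$ are arbitrary complex functions. Let $X,Y\subseteq E$ and $D=X\sd Y$. Then for each $j$,
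\[
 \sum_{a\in D_j}\sg_a(D)\chi(X\sd a)\chi(Y\sd a)=
 \begin{cases}
 (-1)^{|D_1|+\cdots+|D_{j-1}|}\chi(X)\chi(Y)&\hbox{if }|D_j|=1,\\
 0&\hbox{otherwise.}
 \end{cases}
\]
\end{lemma}
\begin{proof}
If $D_j=\{a\}$, then changing $a$ in both sets interchanges $X_j$ and $Y_j$, which leaves $\chi(X)\chi(Y)$ unchanged. If $D_j=\{a,b\}$, then $X_j\sd a=Y_j\sd b$ and $Y_j\sd a=X_j\sd b$. The two products are then equal, and their signs are opposite because $a$ and $b$ are consecutive.
\end{proof}

As a first application of \eqref{triangle}, we show that $Z_2/Z_0$ controls all the $Z_d$.

\begin{lemma}\label{lsplit}
Let $\psi$ be a Wick function, let all blocks have size $2$, and suppose that $Z_0>0$. Then $Z_d=0$ for odd $d$, and $Z_0Z_d\le2Z_2Z_{d-2}$ for even $d\ge2$.
\end{lemma}
\begin{proof}
We have $|X|\equiv d(X)\pmod2$, which gives the first statement. Let $T(X)\subseteq[n]$ be the set of indices of the blocks split by $X$. Put $\chi(X)=\prod_ju_j(X_j)$, and for $T\subseteq[n]$ let
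\[
 f_T(u)=\sum_{X\,:\,T(X)=T}\psi(X)\chi(X),\qquad z_T=\|f_T\|^2.
\]
Thus $Z_d=\sum_{|T|=d}z_T$.

Fix $S,S'\subseteq[n]$. Multiply \eqref{wick} by $\chi(X)\chi(Y)$, and sum over all $X$ and $Y$ with $T(X)=S$ and $T(Y)=S'$. In the terms with $a\in B_j$, replace $(X,Y)$ by $(X\sd a,Y\sd a)$. The conditions become $T(X)=S\sd j$ and $T(Y)=S'\sd j$. For such $X$ and $Y$, the set $X\sd Y$ meets $B_i$ in one element exactly when $i\in S\sd S'$. So Lemma~\ref{lblock} gives
\[
 \sum_{j\in S\sd S'}\sg_j(S\sd S')\,f_{S\sd j}\,f_{S'\sd j}=0.
\]
Given $T$ of size $d$ and $k\in T$, take $S=\{k\}$ and $S'=T\setminus\{k\}$. Then
\[
 f_\emptyset f_T=\sum_{j\in T\setminus\{k\}}\pm f_{\{k,j\}}f_{T\setminus\{k,j\}}.
\]
By \eqref{triangle} and the Cauchy--Schwarz inequality,
\[
 z_\emptyset z_T\le(d-1)\sum_{j\in T\setminus\{k\}}z_{\{k,j\}}\,z_{T\setminus\{k,j\}}.
\]
Summing over $T$ and $k$ gives $dZ_0Z_d\le2(d-1)Z_2Z_{d-2}$.
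\end{proof}

\section{Proof of Theorem~\ref{thgap}}\label{sec_gap}

Let $h$ be a real function on the support of $\pi$, extended by zero to all subsets of $E$. For $X\subseteq E$ let
\[
 \omega(X)=\sum_{a\in E}w(X\sd a),\qquad
 \bar h(X)=\frac1{\omega(X)}\sum_{a\in E}w(X\sd a)h(X\sd a),
\]
with $\bar h(X)=0$ if $\omega(X)=0$. Set
\[
 \cD=\sum_{X\subseteq E}\ \sum_{a\in E}w(X\sd a)\bigl(h(X\sd a)-\bar h(X)\bigr)^2.
\]
Write $P$ for the transition matrix of the walk. In a stationary step, the intermediate set equals $X$ with probability $\omega(X)/(NZ)$. Given this, the initial and final sets are independent, each equal to $X\sd a$ with probability $w(X\sd a)/\omega(X)$. Hence
\begin{equation}\label{dirichlet}
 \ip h{Ph}_\pi=\frac1{NZ}\sum_X\omega(X)\bar h(X)^2\ge0
 \quad\hbox{and}\quad
 \ip h{(I-P)h}_\pi=\frac{\cD}{NZ}.
\end{equation}
In particular the eigenvalues are non-negative. It remains to bound $\Var_\pi(h)$ in terms of $\cD$.

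Let $f$ and $g$ be the forms whose coefficients at $X$ are
\[
 \psi(X)\kappa(X)^{1/2}\qquad\hbox{and}\qquad h(X)\psi(X)\kappa(X)^{1/2},
\]
respectively. Then $\|f\|^2=Z$, and $m=\ip gf/\|f\|^2$ is the mean of $h$. Therefore
\begin{equation}\label{varform}
 \|f\|\,\|g-mf\|=Z\sqrt{\Var_\pi(h)}.
\end{equation}
By Lemma~\ref{lwron}, we need only bound the Wronskians of $f$ and $g$. We do this by writing each one as a sum of products, in which the first factors measure the local changes in $h$.

Fix $k$ and distinct $\alpha,\beta\subseteq B_k$. After a cyclic shift of the order on $E$ we may assume that $B_k$ comes first. We use this order only to define signs; the forms, and the seminorm $\|\cdot\|_*$, are unchanged. Let $b$ be the first element of $\alpha\sd\beta$, and put
\[
 \chi(X)=\prod_{j\ne k}\kappa_j(X_j)^{1/2}u_j(X_j).
\]
Define
\begin{equation}\label{Sdef}
 S=\sum_{\substack{X\,:\,X_k=\alpha\sd b\\ Y\,:\,Y_k=\beta\sd b}}\chi(X)\chi(Y)
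 \sum_{a\in X\sd Y}\sg_a(X\sd Y)\,h(X\sd a)\psi(X\sd a)\psi(Y\sd a).
\end{equation}

\begin{lemma}\label{lident}
We have $W_{k,\alpha,\beta}=\bigl(\kappa_k(\alpha)\kappa_k(\beta)\bigr)^{1/2}S$.
\end{lemma}
\begin{proof}
Replacing $(X,Y)$ by $(X\sd a,Y\sd a)$ does not change $D=X\sd Y$. Hence
\[
 S=\sum_{X,Y}h(X)\psi(X)\psi(Y)\,c(X,Y),
\]
where $c(X,Y)$ is the sum of $\sg_a(D)\chi(X\sd a)\chi(Y\sd a)$ over those $a\in D$ for which
\[
 (X\sd a)_k=\alpha\sd b\qquad\hbox{and}\qquad(Y\sd a)_k=\beta\sd b.
\]
We may assume that $D_k=\alpha\sd\beta$, since otherwise there is no such $a$. We may also assume that $|D|$ is even, since otherwise $\psi(X)\psi(Y)=0$. There are three kinds of term in $c(X,Y)$.

(i) The term $a=b$ is present exactly when $(X_k,Y_k)=(\alpha,\beta)$. Since $b$ is the first element of $D$, this term is $\chi(X)\chi(Y)$.

(ii) If $\alpha\sd\beta=\{b,b'\}$ has two elements, then the term $a=b'$ is present exactly when $(X_k,Y_k)=(\beta,\alpha)$. It is $-\chi(X)\chi(Y)$.

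(iii) The terms with $a\notin B_k$ are present exactly when $(X_k,Y_k)=(\alpha\sd b,\beta\sd b)$. By Lemma~\ref{lblock}, their sum is
\[
 (-1)^{|\alpha\sd\beta|}\,(1-1+1-\cdots)\,\chi(X)\chi(Y),
\]
where the bracket has one term for each $j\ne k$ with $|D_j|=1$. As $|D|$ is even, the number of such $j$ has the parity of $|\alpha\sd\beta|$. If $|\alpha\sd\beta|=2$, the sum is therefore zero. If $|\alpha\sd\beta|=1$, it is $-\chi(X)\chi(Y)$, and in this case $(\alpha\sd b,\beta\sd b)=(\beta,\alpha)$.

So in all cases $c(X,Y)$ equals $\chi(X)\chi(Y)$ when $(X_k,Y_k)=(\alpha,\beta)$, equals $-\chi(X)\chi(Y)$ when $(X_k,Y_k)=(\beta,\alpha)$, and is zero otherwise. Multiplying by $(\kappa_k(\alpha)\kappa_k(\beta))^{1/2}$, we obtain $g^\alpha f^\beta-g^\beta f^\alpha$.
\end{proof}

\begin{lemma}\label{lWbound}
We have $\|W_{k,\alpha,\beta}\|_*\le\delta^{-2}\sqrt{NZ\cD}$.
\end{lemma}
\begin{proof}
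By \eqref{wick}, the inner sum in \eqref{Sdef} is unchanged if we replace $h(X\sd a)$ by $h(X\sd a)-\bar h(X)$. Also, $\sg_a(X\sd Y)=\sg_a(X)\sg_a(Y)$, and the condition $a\in X\sd Y$ says that $|X\cap\{a\}|=i$ and $|Y\cap\{a\}|=1-i$ for some $i\in\{0,1\}$. So Lemma~\ref{lident} gives
\[
 W_{k,\alpha,\beta}=\sum_{a\in E}\ \sum_{i=0}^1p_{a,i}\,q_{a,i},
\]
where
\begin{align*}
 p_{a,i}&=\kappa_k(\alpha)^{1/2}\sum_{\substack{X_k=\alpha\sd b\\ |X\cap\{a\}|=i}}
 \sg_a(X)\bigl(h(X\sd a)-\bar h(X)\bigr)\psi(X\sd a)\chi(X),\\
 q_{a,i}&=\kappa_k(\beta)^{1/2}\sum_{\substack{Y_k=\beta\sd b\\ |Y\cap\{a\}|=1-i}}
 \sg_a(Y)\psi(Y\sd a)\chi(Y).
\end{align*}
These are forms in the variables $u_j$, $j\ne k$, and distinct sets in each sum give distinct monomials.

If $X_k=\alpha\sd b$, then
\[
 \kappa_k(\alpha)\prod_{j\ne k}\kappa_j(X_j)=\kappa(X\sd b)\le\delta^{-2}\kappa(X\sd a),
\]
because $X\sd b$ and $X\sd a$ differ in at most two elements. The same holds for $Y$, with $\beta$ in place of $\alpha$. It follows that
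\[
 \sum_{a,i}\|p_{a,i}\|^2\le\delta^{-2}\cD
 \qquad\hbox{and}\qquad
 \sum_{a,i}\|q_{a,i}\|^2\le\delta^{-2}\sum_a\sum_Yw(Y\sd a)=\delta^{-2}NZ.
\]
By Lemma~\ref{lprod} we have $\|W_{k,\alpha,\beta}\|_*\le\sum_{a,i}\|p_{a,i}\|\,\|q_{a,i}\|$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thgap}]
There are at most $N$ blocks, and at most six pairs $\{\alpha,\beta\}$ for each. By \eqref{varform} and Lemmas~\ref{lwron} and~\ref{lWbound},
\[
 Z\sqrt{\Var_\pi(h)}\le18N\delta^{-2}\sqrt{NZ\cD}.
\]
Squaring and using \eqref{dirichlet}, we find that
\[
 \Var_\pi(h)\le324N^4\delta^{-4}\,\ip h{(I-P)h}_\pi.
\]
Since $h$ was arbitrary, this is the required bound on the spectral gap.
\end{proof}

\section{Proofs of Theorems~\ref{thforest}, \ref{thtree} and~\ref{thparity}}\label{sec_count}

In this section $\psi$ is given by a matrix over $\QQ(\sqrt{-1})$ as in (a) or (b), and we assume $N\ge2$. For $0<\delta\le1$ the function $\kappa(X)=\delta^{d(X)}$ is a $\delta$-bounded interaction. Write $\pi_\delta$ for the corresponding measure, and
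\[
 Z(\delta)=\sum_{d\ge0}Z_d\,\delta^d
\]
for its total weight. The passage from sampling to counting follows the usual annealing method, as in~\cite{JS}.

\begin{lemma}\label{lanneal}
Given a rational $0<\delta_*\le1$ with $Z(\delta_*)\le2Z_0$, one can $\eps$-approximate $Z_0$ in time polynomial in the input size, $1/\delta_*$ and $1/\eps$.
\end{lemma}
\begin{proof}
The value $Z(1)$ can be computed in polynomial time. It is $\det(AA^*)$ in case (a), by the Cauchy--Binet formula, and $\det(I+CC^*)^{1/2}$ in case (b), by its Pfaffian analogue. We can also find a set $X^0$ with $\psi(X^0)\ne0$, by Gaussian elimination in case (a) and by taking $X^0=\emptyset$ in case (b).

By Theorem~\ref{thgap} and the standard spectral bound~\cite[Chapter 12]{LP}, after $\tau$ steps from $X^0$ the exchange walk for $\pi_\delta$ is within total variation distance
\[
 \pi_\delta(X^0)^{-1/2}\exp\bigl(-\tau\delta^4/(324N^4)\bigr)
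\]
of $\pi_\delta$. Here $\pi_\delta(X^0)\ge|\psi(X^0)|^2\delta^N/Z(1)$, and the logarithm of this bound is polynomial in the input size and $\log(1/\delta)$. Each step needs at most $N$ determinants or Pfaffians. Thus we can sample from $\pi_\delta$, with total variation error $\eta$, in time polynomial in the input size, the bit length of $\delta$, $1/\delta$ and $\log(1/\eta)$. Rounding the transition probabilities to use fair random bits does not affect this conclusion.

Let $\delta_i=(1-1/N)^i$, and let $L$ be least such that $\delta_L\le\delta_*$. Then $\delta_L\ge\delta_*/2$ and $L\le1+N\log(1/\delta_*)$. We have
\[
 Z_0=Z(1)\cdot\prod_{i=0}^{L-1}\frac{Z(\delta_{i+1})}{Z(\delta_i)}\cdot\frac{Z_0}{Z(\delta_L)}.
\]
The $i$th ratio in the product is the mean of $(1-1/N)^{d(X)}$ under $\pi_{\delta_i}$. This variable lies in $[1/2,1]$, since $d(X)\le N/2$. The last ratio is the probability that $d(X)=0$ under $\pi_{\delta_L}$, and is at least $1/2$.

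By Hoeffding's inequality, a number of independent samples polynomial in $L$ and $1/\eps$ suffices to estimate all $L+1$ ratios to relative error $\eps/(4L+4)$, with probability at least $7/8$. Choose $\eta$ so that the sampling errors sum to at most $1/8$. Multiplying the estimates gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thparity}]
We may assume that $R$ is a positive integer. By Lemma~\ref{lsplit} we have $Z_{2i}\le(2R)^iZ_0$, and the odd terms vanish. Hence $Z(\delta_*)\le2Z_0$ for $\delta_*=1/(2R)$, and Lemma~\ref{lanneal} applies.
\end{proof}

We now return to hypergraphs. Let $H$ be connected, with $s$ vertices and with all edges of size $2$ or $3$. Form a multigraph $G$ on $V(H)$ by replacing each edge $e$ of $H$ by a path with vertex set $e$. The one or two edges of this path form a block, and $E$ is the edge set of $G$. Let $A$ be the oriented incidence matrix of $G$ with one row deleted. Then $|\psi(X)|=|\det A_X|$ is $1$ if $X$ is a spanning tree of $G$, and $0$ otherwise.

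A set of edges of $H$ has the same components as the union $X$ of its blocks. Each of the two is a forest exactly when the number of components is $s-|X|$. So the spanning forests of $H$ correspond to the spanning forests of $G$ that split no block. In particular, $Z_0=t(H)$.

\begin{proof}[Proof of Theorem~\ref{thforest}]
Let $X$ be a spanning tree of $G$ that splits $d\ge1$ blocks. Delete its edge in the first split block. The two resulting components are joined by some edge of $H$ of size $2$; add the first such edge. This gives a spanning tree that splits $d-1$ blocks, from which $X$ can be recovered by naming two elements of $E$. Hence $Z_d\le N^2Z_{d-1}$. It follows that $Z(\delta_*)\le2Z_0$ for $\delta_*=1/(2N^2)$, and we apply Lemma~\ref{lanneal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thtree}]
Let $X$ be a spanning tree of $G$ that splits two blocks. Deleting its edges in these blocks leaves a forest that corresponds to a spanning forest of $H$ with three components. Hence $Z_2\le N^2t_3(H)\le N^2RZ_0$, and we apply Theorem~\ref{thparity}.
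\end{proof}

\begin{proof}[Proof of Corollary~\ref{clink}]
A perfect matching in one link gives a spanning tree, so $t(H)>0$. Let $F$ be a spanning forest whose components have vertex sets $U_1$, $U_2$ and $U_3$. Each has odd size. We claim that $F$ can be made into a spanning tree by deleting at most one edge and adding at most two.

If some edge of $H$ meets all three sets, add it. Otherwise $s>3$, and we may assume that $U_1$ contains an edge of $F$. Choose such an edge with two vertices $x_1$ and $x_2$ of degree one in $F$, and delete it. The components are now
\[
 U=U_1\setminus\{x_1,x_2\},\quad\{x_1\},\quad\{x_2\},\quad U_2,\quad U_3.
\]
For $i=1,2$ fix a perfect matching in the link of $x_i$. Since $U_2$ and $U_3$ have odd size, a matching edge leaves each of them. No matching edge joins $U_2$ to $U_3$, so these edges end in $U\cup\{x_{3-i}\}$.

Suppose that for some $i$ the vertex $x_{3-i}$ is matched into $U_2$ or $U_3$. Then the other of these sets has a vertex matched into $U$, and the two corresponding edges of $H$ join up the five components. If there is no such $i$, then $H$ has an edge meeting $\{x_1\}$, $U_2$ and $U$, and an edge meeting $\{x_2\}$, $U_3$ and $U$. Again these join up the five components, which proves the claim.

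By the claim, $t_3(H)\le s^2e(H)\,t(H)$, where $e(H)$ is the number of edges of $H$. Now apply Theorem~\ref{thtree}.
\end{proof}

\section{Appendix}

Here we verify the comparisons made in the introduction. All of them use the same construction. Given an $(r-1)$-uniform hypergraph $K$, let $H$ be obtained by adding a new vertex $o$ to every edge. Let $H^+$ be obtained from $H$ by adding the edge $\{o,v\}$ for each vertex $v$ of $K$. Two edges through $o$ that share another vertex form a cycle. Hence the spanning trees of $H$ correspond to the perfect matchings of $K$, and those of $H^+$ to all matchings of $K$.

When $r=3$, so that $K$ is a graph, $t_3(H)$ is the number of matchings that miss exactly two vertices. Theorem~\ref{thforest} for $H^+$ and Theorem~\ref{thtree} for $H$ are then the results of Jerrum and Sinclair~\cite{JS}, of which we have therefore given a new proof.

When $r\ge4$, deciding whether $K$ has a perfect matching is NP-complete, and hence so is deciding whether $t(H)>0$. Finally, let $\Gamma$ be a cubic graph. Let $K$ have vertex set $E(\Gamma)$ and, for each vertex of $\Gamma$, five copies of the triple of edges at that vertex. Then $H^+$ has edges of sizes $2$ and $4$, those of size $2$ form a spanning star, and
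\[
 t(H^+)=\sum_I5^{|I|},
\]
where the sum is over the independent sets of $\Gamma$. Sly and Sun~\cite{SS} proved that, unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS for $\sum_I\lambda^{|I|}$ on cubic graphs for any fixed $\lambda>4$. So the bound on the edge size in Theorem~\ref{thforest} is best possible.

\end{document}
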